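\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Qm}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\eu}{\mathbf{e}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor}{Corollary}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title[Aubry sets without periodic orbits]{A smooth counterexample to Ma\~n\'e's conjecture in every dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\hrule\medskip
\noindent R\'esum\'e: Sur toute vari\'et\'e ferm\'ee de dimension au moins quatre, ou non orientable de dimension trois, nous construisons un ouvert de hamiltoniens de Tonelli lisses dont l'ensemble d'Aubry ne contient aucune orbite p\'eriodique.
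\medskip\hrule\medskip
\noindent Abstract: On every closed manifold of dimension at least four, and on every closed non-orientable three-manifold, we construct an open set of smooth Tonelli Hamiltonians whose Aubry set contains no periodic orbit. Ma\~n\'e's conjecture is therefore false in the $C^\infty$ topology, already with three degrees of freedom.
\medskip\hrule\bigskip

Let $M$ be a closed connected manifold, and let $H:T^*M\to\Rm$ be a smooth Tonelli Hamiltonian, that is, superlinear with positive definite Hessian in the fibres. The critical value $\alpha(H)$ is the least $c$ for which $H(x,du_x)=c$ has a sub-solution. Bernard \cite{B1} proved that some critical sub-solution is $C^{1,1}$ and strict outside of the projected Aubry set. The Aubry set is an invariant part of the graph of its differential, and it carries the minimizing measures. Ma\~n\'e \cite{M1,M2} conjectured that, for every $H$ and a generic potential $V\in C^\infty(M)$, the minimizing measure of $H+V$ is carried by a periodic orbit or a fixed point. By \cite{B2}, this would also make smooth critical sub-solutions generic. We prove:

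\begin{thmA}
Assume that $\dim M\geq4$, or that $M$ is non-orientable of dimension $3$. There exist a smooth Tonelli Hamiltonian $H_0$, an integer $r$ and a compact subset of $T^*M$ with the following property. If a Tonelli Hamiltonian $H$ is sufficiently $C^r$-close to $H_0$ on this set, then its Aubry set contains no periodic orbit and no fixed point.
\end{thmA}

Adding a small potential, or translating by a small closed form, is such a perturbation. Hence:

\begin{cor}
On these manifolds, Ma\~n\'e's conjecture fails in the $C^\infty$ topology, and in the $C^{r'}$ topology for each $r'\geq r$. So does its weak form \cite{Ma}, which only asks for an open and dense set of cohomology classes with a periodic minimizing measure.
\end{cor}

The known results point in the other direction. Figalli and Rifford \cite{FR} closed Aubry sets by $C^1$-small potentials. On surfaces, the conjecture in the $C^2$ topology is the object of \cite{CFR,C}, and Du, Su and Thieullen \cite{DST} have just proved it in that topology in all dimensions. Robustly non-periodic optimal measures were found for certain subshifts by Huang, Jenkinson, Xu and Zhang \cite{HJXZ}. There the dynamics is fixed, whereas here the perturbation moves the orbits.

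Our integer $r$ is very large. We say nothing about surfaces, and orientable three-manifolds escape the method for a reason given after Lemma \ref{rigid}.

Theorem A is deduced from a statement with two degrees of freedom and periodic time. Let $R(x,y)=(x,-y)$.

\begin{thmB}
There exist an integer $K$, a square torus $\Sigma$ containing a disc $3D$ centered at $0$, and a smooth Hamiltonian
$$h_0=\tfrac12a(t)|p|^2+p\cdot X(t,z)-w(t,z),\qquad a>0,$$
on the mapping torus of $R:\Sigma\to\Sigma$, with the following property. Let $h$ be equal to $h_0$ outside of a given compact set and sufficiently $C^{K+2}$-close to $h_0$. Then the minimizing measures of $h$ lie above $D$, and none of them is periodic.
\end{thmB}

We construct a class of systems each of which confines its minimizers to a thin tube, of much longer period, on which it is again a system of the class. The planar map underlying the system executes a program, whose effect on a small disc is that same map. The program cancels every small perturbation to first order, with the exception of a uniform dilation. This last error is removed with the help of the kinetic energy.

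Several ideas come from elsewhere. Self-simulation with error correction goes back to G\'acs \cite{G}, see also \cite{DRS}, and computation by planar maps to Moore \cite{Mo}. Words whose errors cancel are used in quantum control \cite{KV,BG}. The realization of arbitrary maps as rescaled return maps is due to Bonatti and D\'\i az \cite{BD} and Turaev \cite{T}, see also \cite{BGH}.

Section \ref{sys} fixes the language and Section \ref{alg} contains the algebra. The map is built in Section \ref{mach} and renormalized in Section \ref{ren}. Theorem B is proved in Section \ref{min} and Theorem A in Section \ref{aut}. Two elementary tools are proved in the Appendices.

\section{Systems and scales}\label{sys}

A \emph{step} is a pair $(\phi,w)$, where $\phi$ is a diffeomorphism of the plane and $w$ is a function, the \emph{cost}. Steps are composed by composing the maps and adding the costs along the orbit. Words of steps are read chronologically.

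A \emph{system} is a periodic sequence of \emph{stages}. A stage is a time interval carrying a Hamiltonian
$$Q(t,z,p)+p\cdot Y(t,z)-v(t,z),\qquad Q=O(|p|^2),$$
followed by a step, its \emph{jump}. We think of the jumps as the nominal dynamics, and of $Y,v$ as errors. We set $A=\partial_p^2Q$, and always assume that $0<A(t,z,p)\leq2A(t,z,p')$ for all $p,p'$. The action of a curve is the sum of its \emph{energy} $\mathcal E=\int Q^*(\dot z-Y)\,dt\geq0$, of $\int v\,dt$, and of the costs of the jumps. Here $Q^*$ is the Legendre transform, so that
\begin{equation}\label{dev}
\Big(\int|\dot z-Y|\,dt\Big)^2\leq4\,\mathcal E\int\sup_z|A(t,z,0)|\,dt .
\end{equation}

We use three operations which preserve the variational problem. The first is a time-dependent change of coordinates. The second is the subtraction of the total derivative of a function $u(t,z)$, a \emph{gauge}. It translates $p$ by $du$, and replaces $Y$ and $v$ by
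\begin{equation}\label{gauge}
Y+\partial_pQ(du),\qquad v-\partial_tu-du\cdot Y-Q(du).
\end{equation}
The third is the division of the action by $\theta>0$. It divides $v$ and the costs by $\theta$, and replaces $A(p)$ by $\theta A(\theta p)$.

Consecutive stages can be \emph{merged}, by using the partial products of the jumps as coordinates and the accumulated cost as a gauge. In the same way, a small smooth discrepancy in a jump can be turned into an error. Until Section \ref{min}, terms of the action which depend only on time are dropped.

Everything depends on a large parameter $P$. A constant is \emph{absolute} if it depends on none of the choices below. We set
$$\delta=P^{-C_0},\qquad\rho=\delta^{C_1}.$$
We write $X\lesssim X'$ if $X\leq P^CX'$, and $X\preceq X'$ if $X\leq\delta^{-C}X'$, with $C$ absolute, for all large $P$. We write $\asymp$ when $\preceq$ holds both ways. The integers $C_0,C_1$ are much larger than the finitely many absolute exponents which occur. With the absolute exponent $c$ of Lemma \ref{approx}, we put
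$$G=1000C_0C_1,\quad n=P^{1/(16c^2G)},\quad b=n^{-2c},\quad b'=b^{2c}=P^{-1/(4G)}.$$
We choose an even integer $k_0$ such that $n^{-k_0}\leq P^{-2G}$, and set
$$\tau=P^{-1/k_0},\qquad k=4Gk_0,\qquad K=2k.$$
A quantity $\preceq P^{-G}$ is \emph{negligible}; so are $n^{-k_0}$, $\tau^k$ and $b^{k/4}$. The constants in $O(\cdot)$ may depend on every choice but $P$. The parameter $P$ is chosen last, in such a way that all the scales used are powers of $2$.

Let $D$ be a large fixed disc. Consider functions $f$ which are constant near $0$ and outside of $D/2$, and such that $f$ and its Hamiltonian flow up to time one have $C^j$ norms $O(n^j)$ for each $j$. An \emph{$n$-letter} is the time-one map of such a function, or a cost $tf$ with $|t|\lesssim1$, or the reflection $R$. The $n$-letters are called \emph{ordinary}. We shall also use a few $(1/b)$-letters, called \emph{special}.

\section{Cancellation of errors}\label{alg}

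This section does not involve $P$. A \emph{gate} is one of the following steps:
\begin{itemize}
\item an element of $SL_2(\Qm)$;
\item a shear $u_j^t(x,y)=(x,y+tx^j)$, with $0\leq j\leq3$ and $t\in\Qm$;
\item a cost $tx$, with $t\in\Qm$;
\item one of two copies $R,\bar R$ of the reflection, inverse to each other.
\end{itemize}
The \emph{degree} of a word is the number of $R$ minus the number of $\bar R$. A word is \emph{null} if it has degree zero and its product is the identity with zero cost. Let $\Gamma$ be the group of maps generated by the gates with integer coefficients.

Let $\fg$ be the direct sum of the space of polynomial vector fields with constant divergence and of the space of polynomials modulo constants. A step acts on both summands by pull-back under its map. A linear map is \emph{split} if it respects the two summands. Let $\eu=\frac12(x\partial_x+y\partial_y)$, and let $\fj$ be the quotient of $\fg$ by $\eu$ and by the terms of degree $>k$.

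An \emph{assignment} $E$ gives to each gate $g$ an error $E_g\in\fg$ of degree at most $4k$. The error of a word is
\begin{equation}\label{add}
E_{g_1\cdots g_l}=\sum_i(g_{i-1}\circ\cdots\circ g_1)^*E_{g_i}.
\end{equation}

\begin{lem}\label{pos}
Let $F\subset\fg$ be a finite-dimensional split subspace, and $\Lambda$ a linear form on the space of split maps $F\to\fj$. If $\Lambda(h^*)$ is bounded below on each set $\{h\in\Gamma:h(0)=z\}$, then $\Lambda=0$.
\end{lem}

\begin{proof}
Write $\Lambda(h^*)=\sum\ell_a(h^*Y_a)+\sum\ell'_a(v_a\circ h)$, with independent fields $Y_a$ and independent functions $v_a$. We view the $\ell_a$ as forms on Hamiltonians. Suppose that $j\geq1$ is the largest degree in which one of the forms $\ell_a,\ell'_a$ is not zero.

Let $f$ be homogeneous of degree $j+1$, with Hamiltonian field $X_f$. For $z\in\Zm^2$ and $B\in GL_2(\Zm)$, set $h=z+B^{-1}(\cdot)$ and
$$\Theta=\sum\ell_a\big(df\cdot BY_a(z)\big)\pm\det B\sum\ell'_a\big(df\cdot BX_{v_a}(z)\big),$$
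where the sign depends only on conventions.

Assume that $j\geq2$. Cubic forms generate all forms of higher degree under the Poisson bracket. So, for a spanning set of $f$, commutators of conjugates of $u_2^1$ provide $g\in\Gamma$ with $g=\mathrm{id}+X_f+O(|z|^{j+1})$. By the choice of $j$, we have $\Lambda((h\circ g^l)^*)=\Lambda(h^*)\pm l\Theta$ for $l\in\Zm$. Hence $\Theta=0$. The matrices $B$ of either determinant span all matrices, so each of the two sums in $\Theta$ vanishes for every matrix $B$ and every $f$. Taking $B$ of rank one, we get $\sum\ell_a(f')Y_a(z)=\sum\ell'_a(f')dv_a(z)=0$ for each form $f'$ of degree $j$. This holds for all $z\in\Zm^2$, a contradiction.

If $j=1$, then $\Lambda(h^*)$ is itself linear in $B$ for each value of $\det B$. It is odd and bounded below, hence bounded, hence zero. We conclude in the same way.
\end{proof}

\begin{lem}\label{neg}
For each null word $\mathbf n$ and each rational split map $T:\fg\to\fj$, there is a null word whose error, for every assignment, is $T(E_{\mathbf n})$ in $\fj$.
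\end{lem}

\begin{proof}
Take a finite symmetric set of gates containing those of $\mathbf n$ and generators of $\Gamma$. The maps $E\mapsto E_{\mathbf m}\in\fj$, where $\mathbf m$ is a null word in these gates, form a semigroup $\mathcal N$ of rational points of a finite-dimensional space. Let $\Lambda$ be a linear form which is non-negative on $\mathcal N$. The words $h\,\mathbf m^lh^{-1}$, $l\to\infty$, show that $\Lambda(h^*E_{\mathbf m})\geq0$ for $h\in\Gamma$. By Lemma \ref{pos}, $\Lambda$ vanishes on $T'E_{\mathbf m}$ for each split $T'$, and in particular on $\mathcal N$. So the convex cone of $\mathcal N$ is a vector space containing $TE_{\mathbf n}$. By rationality, $\mathcal N$ is a group containing a positive multiple of $TE_{\mathbf n}$.

It remains to divide by an integer. If all gates are allowed, the realizable maps form a group which is stable under $SL_2(\Qm)$ acting on $\fj$. By finite differences, the ring generated by this action contains the rational multiples of the two nilpotent generators of $\mathfrak{sl}_2$. It contains $\Qm\cdot\mathrm{Id}$, because the Casimir operator is invertible on $\fj$.
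\end{proof}

\begin{lem}\label{rigid}
If all null words have error zero in $\fg$, then there are $Z\in\fg$ and $\sigma\in\Rm$ such that $E_g=g^*Z-Z+\sigma w_g$ for each word $g$, where $w_g$ is its cost.
\end{lem}

\begin{proof}
The error is a cocycle on the group of pairs (product, degree). Since $RR$ is central, $E_{RR}$ is an invariant element of $\fg$, hence zero. So the degree plays no role.

Let $u^t$ be a one-parameter group of shears or costs. It acts locally unipotently on $\fg$, so $E_{u^1}=\sum_{i<l}(u^{i/l})^*E_{u^{1/l}}$ determines $E_{u^{1/l}}$. It follows that $E_{u^t}=\int_0^t(u^s)^*\Delta\,ds$ for a unique $\Delta\in\fg$. In particular the cocycle is polynomial on the unipotent subgroups of $SL_2(\Qm)$. Hence it extends smoothly to $SL_2(\Rm)$, where it is a coboundary by Whitehead's Lemma. After subtracting a coboundary, and averaging over $R$, we may assume that $E$ vanishes on all linear gates.

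Let $\Delta_j$ correspond to $u_j^t$, and $\Delta$ to the cost $tx$. These groups commute with $u_1^t$, so each of these elements has the form $(f(x)\partial_y+a\eu,\,g(x))$. Conjugation by the diagonal matrices of determinant $\pm1$ then gives $\Delta_j=(c_jx^j\partial_y,0)$ and $\Delta=(0,\sigma x)$. The coboundary of a multiple of $\eu$ makes $c_0=0$. Conjugation by a translation now gives $c_j(x+1)^j=c_jx^j$, first for $j=2$ and then for $j=3$. So $c_2=c_3=0$.
\end{proof}

The reflection is used to exclude the term $(0,x^{j+1})$ from $\Delta_j$. Without it, the symplectic action of an area-preserving map would be a cost error that cannot be corrected. This is why our tubes are not orientable.

\begin{prop}\label{corr}
Let $S$ be a finite set of words whose products fix the origin. There exist \emph{corrected words} $\hat s$, $s\in S$, with the same product and degree as $s$, and two null words $\hat t_\pm$, such that for every assignment
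$$E_{\hat s}=s^*Z-Z+\sigma w_s,\qquad E_{\hat t_\pm}=\pm(\dv E_{\mathrm{id}})\,\partial_y\qquad\text{in }\fj.$$
Here $Z$ is a split linear function of $E$, and $\sigma$ is a linear function of its scalar part. All these words have the same length, a power of $2$.
\end{prop}

\begin{proof}
Subtract from $(E_s)_{s\in S}$ its image under a rational split projection onto the families $(s^*Z-Z+\sigma w_s)_s$. By Lemma \ref{rigid}, the difference vanishes whenever all the $E_{\mathbf n}$ do. So each of its components is a finite sum of terms $T(E_{\mathbf n})$, with $T$ rational and split. By Lemma \ref{neg}, we can cancel it by a null word placed before $s$. The same Lemma gives $\hat t_\pm$.

For each $l$, it also gives a null word with error $-E_{\mathrm{id}}/l$. Thus there is a null word with zero error and length $1$ modulo $l$. Such words therefore have all large lengths, and we use them as padding.
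\end{proof}

Proposition \ref{corr} requires that a gate have the same error each time it is used. The choice of the gates at each time brings errors of its own, which need another device.

A \emph{chain} is a sequence of polynomials $y_0,\dots,y_m$ on the plane, such that $y_{i+1}-y_{i-1}$ is a polynomial in $y_i$, and whose \emph{frames} $h_i=(y_i,y_{i+1})$, $0\leq i<m$, have Jacobian $\pm1$. Each frame carries a label $c_i\in\{-1,0,1\}$. Let $F\subset\fg$ consist of the elements of degree at most $k$ with zero divergence, and set
$$T_c=\sum_{c_i=c}h_i^*:F\to\fj.$$
We write the elements of $F$ as pairs (Hamiltonian, function). We call
$$X=\big(f(y)+f(x),\,g(y)-g(x)\big)$$
\emph{exact}, and put $X'=(f(y),g(y))$. For such $X$ the sum over all frames telescopes:
\begin{equation}\label{tel}
\sum_ih_i^*X=h_{m-1}^*X'-(y_1,y_0)^*X'.
\end{equation}
We extend $X\mapsto X'$ to a split linear map on $F$.

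\begin{lem}\label{chain}
Let $s$ be the map of a gate, let $d\in\Rm$, and let $m$ be a large integer with $(-1)^m=\det Ds$. There is a chain with
$$(y_1,y_0)=(x+d,y),\qquad(y_{m-1},y_m)=s-(d,0),\qquad c_0=c_{m-1}=0,$$
such that $T_{-1}X=-X'$, $T_0X=0$ and $T_1X=s^*X'$. It can be continued smoothly when the numbers $y_2(0),\dots,y_{m-2}(0)$ are slightly changed, and when $s$ is composed with a small translation.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the space of triples of split maps $F\to\fj$ whose sum vanishes on the exact elements. By (\ref{tel}), a chain with the given ends misses the target by an element of $\mathcal V$. A \emph{loop} is one period of a periodic chain, and its triple belongs to $\mathcal V$.

If $X$ has zero sum over each loop, then it is exact. Indeed, let $f$ be one of its components, with $\epsilon=-1$ for the Hamiltonian and $\epsilon=1$ for the function. The loop $(x,y)$ shows that $f(x,y)+\epsilon f(y,x)$ is constant. The loops $(x,y,x+a,y+a')$ then show that $\partial_x\partial_yf$ is constant. Modulo exact elements, only $f=xy$ with $\epsilon=-1$ remains. Its sum over the loop $y_{i+1}=y_{i-1}-(-1)^iy_i$, of length $12$, is $-4(x^2+xy+y^2)\neq0$.

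Labels are arbitrary, so a triple $(X_c)$ with zero sum over all labelled loops consists of three equal exact elements. Now compose the loops with maps $h$ generated by real shears and $R$. By Lemma \ref{pos}, no non-zero form on $\mathcal V$ is non-negative on all the resulting triples. Nor can it be locally constant in $h$, with $h(0)$ fixed, for all loops. By the second fact, the triple of some finite union of loops is a submersive function of parameters which do not move the values at $0$. Take many copies of this union. By the first fact, we can add other loops and obtain a family whose triple $\Phi(t)\in\mathcal V$ has a regular zero.

The moves $(x,y)\mapsto(y,x+f(y))$ generate, as a semigroup, a group containing all these maps $h$. So we can join the prescribed ends by a chain which runs $l$ times around each of our loops. Adding constants to the $y_i$ preserves chains, so we keep the values at $0$ independent of $t$. The equation to solve is $l\Phi(t)+\Psi(t)=0$, where $\Psi$ is bounded in $C^1$. It has a regular solution for large $l$. A bounded number of loops of length $2$ adjusts $m$. The last assertion is the implicit function theorem.
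\end{proof}

\section{A word which contains its own program}\label{mach}

Let $S$ consist of the identity, $R$, the gates of Lemma \ref{approx}, the costs $\pm x$, and the \emph{wall}. The wall is a word of degree zero whose product is the identity with cost $|z|^{k_0}$. It exists because the span of the functions $x\circ h$ is affine invariant and has unbounded degree. We fix the words of Proposition \ref{corr}.

\subsection*{Instructions}
Consider the identity, and the gates of these words with their inverses, in the coordinate $\zeta=b'z$. A linear gate is unchanged. The gate $u_j^t$, $j\geq2$, becomes $u_j^t$ repeated $b'^{1-j}$ times. The gate $u_0^t$ becomes $u_0^{tb'}$, and a cost is divided by $b'$. This gives a bounded list of \emph{instructions}, numbered $d=1,2,\dots$ The identity instruction is called a \emph{wait}.

Lemma \ref{chain} gives a chain, in the variable $\zeta$, for each instruction and its number $d$. We take all lengths equal to the same even number $m$, except $m+1$ for $R$ and $m-1$ for $\bar R$. We arrange that the interior values $y_i(0)$ of all the chains are distinct, non-zero and independent of $P$.

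Put $d_i=d$ if $c_i=0$, and $d_i=0$ otherwise. Put $x_i=y_{i+1}-d_i$ for $i<m$, and $x_m=y_{m-1}+d$. Then $(x_0,y_0)=\zeta$ and $(x_m,y_m)=s(\zeta)$. One goes from $(x_i,y_i)$ to $(x_{i+1},y_{i+1})$ by
\begin{equation}\label{pass}
(x,y)\mapsto(y+d_i,x+d_i)\quad\text{followed by}\quad(x,y)\mapsto(x+\psi(y),y).
\end{equation}
Since the values $y_i(0)$ are distinct, a single function $\psi$, vanishing near $0$, serves for all instructions and all $i$ when $\zeta$ is small.

\subsection*{Executing a program}
Let $N\geq P^5$ be an absolute power of $P$, and let $\alpha=1/P+1/N$, which has order $N$ in $\Rm/\Zm$. A \emph{program} is a sequence of instructions $(d_a)$, $a\in\Zm/N$.

Divide a round annulus of area one into columns of angular width $\omega=\delta^4$. The \emph{site} $a$ is the column starting at the angle $a\alpha$, and the site $a+\frac12$ starts at $a\alpha+1/2N$. In a column, the local coordinates $(x,y)$ denote the point displaced by $(\omega bx,by)$ from the center, in angle-action coordinates. The instruction $d_a$ is executed by visiting, for each $i$, the point $(x_i,y_i)$ of the site $a+c_i/2$. It ends in the site $a+1$.

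Appendix \ref{exch} shows how to cut the annulus into a square and to operate on the binary digits of the columns with ordinary letters. It also provides \emph{guards}. These are non-negative costs which vanish near the centers of the sites, and are at least $B$ wherever the operations are not valid. The absolute power $B$ of $P$ is chosen in Section \ref{min}.

The \emph{packed position} is obtained by putting last the digits which distinguish the sites, and applying the baker map $\log_2(1/\delta)$ times. The sites are then rectangles of width $\delta^3$ and height $\delta$, all within $2\delta$ of a corner $z_0$ of the square.

A \emph{pass} is a word of letters which starts and ends in the packed position, and does the following.
\begin{enumerate}
\item It begins with a distinguished identity letter, the \emph{header}. Guards then check that the point is near the center of a site.
\item It \emph{tests} that the point is near one of the points $(x_i,y_i)(0)$. In the site $a$, we allow those of the instruction $d_a$ with label $0$. In the other sites, we allow all those with label $\pm1$.
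\item It applies $(x,y)\mapsto(y+d,x+d)$, where $d=d_a$ in the site $a$ and $d=0$ in the other sites.
\item On the annulus, it applies a special cost and a special twist, both depending only on $y$.
\end{enumerate}

The twist is the shear of (\ref{pass}) together with the rotation to the next site. The angle of that rotation is constant near each $y_i(0)$, and does not depend on $a$. The cost, placed near the values $y=d$ and $y=0$, is the cost of the instruction plus the \emph{quadratic cost}
\begin{equation}\label{quad}
\eta\,(x_{\rm in}^2+y_{\rm out}^2)/L,\qquad L=P^4 .
\end{equation}
Here $x_{\rm in}$ and $y_{\rm out}$ are coordinates of $z=\zeta/b'$ before and after the instruction, and $\eta$ is a small constant.

For the test, we first translate locally by a large multiple of $d$, so that a single finite set $F_*$ is to be recognized. We take $|F_*|+1$ pairwise independent linear forms. Each is in turn made into the coordinate $y$ by a local linear map. On the annulus, we then apply a special cost depending only on $y$, which vanishes near the image of $F_*$ and equals $B$ slightly further. The local maps are then undone. A point which passes all these tests is near $F_*$, since two of the forms select the same point.

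\subsection*{The program of a gate}
Let $J=1/b'$. Start with the (repeated) instructions $g,\bar g$ which realize a gate and its inverse. Replace $g$ by $g\bar gg\cdots\bar gg$, with $J+1$ copies of $g$. Insert at most $P$ waits before each factor, so that the copies of $g$ start within $2/P$ of the angles $i/(J+1)$, and those of $\bar g$ within $2/P$ of the angles $i/J$. Angles are counted from the initial one. Do the same for $\bar g$, and repeat the substitution $4G$ times. The result has length at most $P^3$. Waits placed at the beginning bring this length to $L$.

This is the program of the gate. It takes $mL$ passes, plus the degree of the gate. A \emph{unit} is the program of one of the words $\hat s$ or $\hat t_\pm$, followed by $P^2-1$ corrected walls.

\subsection*{Self-reference}
Our alphabet of letters has bounded size. It has four versions, indexed by $i\in\Zm/4$, which differ only by the letters used to write the number $i$ in two digits.

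\begin{lem}\label{quine}
Let $U$ be a large absolute power of $P$, and $N=U^3P^2$. For each $i$ and each letter $g$, let a \emph{string} $\mathbf s_i(g)$ of $U$ instructions be given. There is a word $\mathbf w=g_1\cdots g_{N/U}$ which, read in the version $i$, is a pass for the program $\mathbf s_i(g_1)\cdots\mathbf s_i(g_{N/U})$. The header and $R$ occur exactly once in $\mathbf w$.
\end{lem}

\begin{proof}
The translations in (2) and (3) require that $d_a$ be computed in work digits, and erased before each return to the annulus. This happens twice. We look for
$$\mathbf w=\mathbf p_0\,\mathbf q\,\mathbf p_1\,\mathbf q\,\mathbf p_2\,\mathbf q\,\mathbf p_3\,\mathbf q\,\mathbf p_4\,(\text{identity letters}),$$
where the $\mathbf p_j$ have lengths fixed in advance, at least $U^2/8$ and with sum $U^2$. Let $\pi_0,\pi_1,\dots$ be their letters. The word $\mathbf q$ consists of $U^2$ segments of length $P$. The segment $j$ adds the code of $\pi_j$ to an output register if an index register is zero, then subtracts $1$ from the index modulo $U^2$. So $\mathbf q$ looks up $\pi_j$ from $j$, and its segment $j$ depends only on the letter $\pi_j$.

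Given the angle $j/N$, one computes $a=j(1-N/P)$ modulo $N$. The digits of $a$ give a position in $\mathbf w$ and a position in a string. Comparisons and subtractions tell which letter $\pi_{j'}$ is needed: either the letter at this position, or the one described by the segment containing it. After one use of $\mathbf q$, the table of the possible segments gives the letter of $\mathbf w$, and the table of the strings gives $d_a$. Erasing is the same computation run backwards; the action of $\mathbf q$ is an involution.

Apart from $\mathbf q$, this uses $O(\log P)$ work digits and $U(\log P)^{O(1)}$ letters, none of which depends on the $\pi_j$. Together with the other operations of the pass and identity letters, it defines the $\mathbf p_j$. These in turn define $\mathbf q$.
\end{proof}

Our strings will be made of units. They will have degree zero, except that of $R$, which has degree one. So the program takes $q=mN+1$ passes, whatever the strings are.

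\section{The renormalization}\label{ren}

Consider a system on the disc of radius $n$ whose jumps are the letters of $\mathbf w$, in the version $i$. The norm $\|\cdot\|$ is the integral over one period of the $C^K$ norm in space. Derivatives are taken at the scale $b^{1/2}$ in the stages of ordinary letters, and $b'^{1/2}$ in those of special letters. For $A$ we include the derivatives with respect to $\kappa_i^{1/2}p$, on the ball $|p|\leq\kappa_i^{-1/2}$, where $\kappa_i$ is given below. We set
$$\epsilon_Y=\|Y\|,\qquad\lambda=\int\dv Y(t,z_0)\,dt,\qquad\kappa=\int_{\rm header}A^{xx}(t,z_0,0)\,dt .$$
Let $\epsilon_J$ be the norm of $\dv Y-\dv Y(t,z_0)$, taken on $D$ and with $K-1$ derivatives. The system is \emph{of type $i$} if
$$
\begin{array}{c|cccc}
i&0&1&2&3\\\hline
\kappa_i=&\rho^{77}&\rho^{100}&\rho^{137}&\rho^{174}\\
\epsilon_Y\leq&\rho^{39}&\rho^{70}&\rho^{70}&\rho^{70}\\
\epsilon_J\leq&\rho^{75}&\rho^{76}&\rho^{99}&\rho^{136}
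\end{array}
$$
and
$$\|v\|\leq\delta^{0.9},\qquad|\lambda|\leq\rho^{75}\delta^{-i/10},\qquad|\kappa/\kappa_i-1|\leq(i+1)\delta^{0.7},$$
and if $\|A\|$ is at most $\delta^{-0.01}\kappa$ in the header and $\rho\kappa$ in the other stages.

\begin{prop}\label{key}
The strings can be chosen with the following property. Each system of type $i$, followed along its program for $q$ periods, is transformed into a system of type $i+1$ by the operations of Section \ref{sys} and the removal of a non-negative cost which vanishes on $D$. The action is divided by a number less than $\rho$.
\end{prop}

We first describe the system at the level of units, in the coordinate $z/\tau$, which we still call $z$. The nominal jump of a unit is $s$, followed by the cost $(P-1/P)|z|^{k_0}$ of its walls. For $\hat t_\pm$, we replace $s$ by the translation by $\pm(0,mL\lambda/\tau)$. By Lemma \ref{approx}, any real cost $tx$, $|t|\leq\rho$, is given up to a negligible error by at most $n$ units. We count such a cost as paid in the last of these units.

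\begin{lem}\label{first}
Along a program made of units, a system of type $i$ can be written, on any fixed disc, as an \emph{intermediate system} with one stage per unit and the nominal jumps. In unscaled norms,
$$\|v\|\preceq\epsilon_Y+\kappa,\qquad\|Y-\lambda_*\eu\|\preceq e:=\epsilon_Y^2+\kappa+\epsilon_J,$$
$$\|\dv Y-\lambda_*-\sigma'w\|\preceq\epsilon_Y^2+\kappa .$$
Here $w$ is the cost of the stage, and $\lambda_*,\sigma'$ depend only on time, with
$$\int|\lambda_*|\lesssim|\lambda|+\epsilon_J,\qquad\Big|\int\lambda_*-q\lambda\Big|+\int|\sigma'|\lesssim\epsilon_J.$$
For $|p|\leq\rho\kappa_i^{-1/2}$ we have $\|A\|\lesssim\bar\kappa$, and on a unit of kind $s$
\begin{equation}\label{kin}
\Big|\int A\,dt-\xi\bar\kappa A_s(z)\Big|\lesssim\delta^{0.99}\bar\kappa,\qquad|\xi-\kappa/\kappa_i|\leq\delta^{0.8}.
\end{equation}
The number $\xi$ is the same for all units. The number $\bar\kappa\asymp\kappa_i$ and the tensors $A_s$ depend neither on the errors nor on the program, and $1\lesssim A_s\lesssim1$ as quadratic forms.
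\end{lem}

\begin{proof}
We cut the passes just after the twist. Guards and tests vanish on the region considered. Write $Y=Y_1+Y_2$ on $D$, where $\dv Y_1=\dv Y(t,z_0)$, and $Y_2=O(\epsilon_J)$ with $K-1$ derivatives. We count (\ref{quad}) as a part of $v$. The error of an instruction is obtained by pulling back $(Y_1,v)$ by the nominal maps and integrating in time. These errors add as in (\ref{add}). Pull-back multiplies the size of a field by a factor $\preceq1$, and that of a function by a factor $\lesssim1$. We compute modulo negligible terms and modulo \emph{coboundaries} $s_a^*Z_{a+1}-Z_a$, where $s_a$ is the map of the instruction $d_a$.

\emph{Ordinary letters.} During a pass, all the points of a site undergo the same maps. So the ordinary letters contribute $h_i^*(\lambda_0\eu+X_j)$, where $\lambda_0$ is a constant, and $X_j$ has zero divergence and depends only on the site $j$. In local coordinates each derivative of $X_j$ gains $b^{1/2}$, up to logarithms. We may thus replace $X_j$ by its Taylor polynomial in $F$. By Lemma \ref{chain}, the $X_j$ contribute
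$$s_a^*X'_{a+1/2}-X'_{a-1/2}$$
to the instruction $d_a$, up to terms of order $k$ in $\zeta=O(b')$. This is a coboundary. The term in $\lambda_0$ does not depend on $a$.

\emph{Special letters.} They are all applied on the annulus, at the angle $a\alpha$ plus a quantity determined by the instruction and by $z$. So they contribute $E_d(a\alpha,z)$, with $d=d_a$. Each derivative of $E_d$ in the angle costs $b'^{-1/2}$, and each derivative in $z$ gains $b'^{1/2}$. We may thus keep only the harmonics $|j|<J$ and the terms of degree at most $k$. For a repeated instruction the degree remains at most $4k$.

Since $|e^{2\pi ij\alpha}-1|\geq1/P$ for $0<|j|<J$, a coboundary makes the error of the wait independent of the angle. Each substitution in the program of a gate then multiplies the non-zero harmonics by $O(J^2/P)\leq P^{-1/2}$. After $4G$ substitutions they are negligible. Each gate thus has an error which does not depend on its place, and Proposition \ref{corr} applies. The error of a corrected word is
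\begin{equation}\label{res}
(\text{number of passes})\,\lambda\eu+\sigma w_s,
\end{equation}
plus $\pm mL\lambda\partial_y$ for $\hat t_\pm$, plus terms of degree $>k$. The latter are negligible after rescaling by $\tau$. We have $|\sigma-\sigma_0|\lesssim\delta^{0.9}$, where $\sigma_0=O(\eta)$ comes from (\ref{quad}).

\emph{Change of variables.} In each corrected word, integrate in time the Taylor polynomial of degree $k$ of the pulled-back errors, starting from the value given by the coboundary. We obtain a polynomial field $Z(t,z)$, of size $\preceq\epsilon_Y$, and a polynomial function. We use the function, plus the accumulated nominal cost, as a gauge, and $z+Z(t,z)$ as a change of coordinates. As these are polynomials, no derivative is lost. The Taylor remainders are negligible in $C^K$ after rescaling by $\tau$.

What remains is (\ref{res}), the terms quadratic in $Y$, and the terms of (\ref{gauge}). The latter are $\preceq\kappa$ for $Y$ and $\preceq\epsilon_Y+\kappa$ for $v$. We divide the action by $1+\sigma$.

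The function $\dv Y_2$ is transformed by pull-back exactly as $v$ is. So the same computation gives a polynomial $u(t,z)$ whose total derivative reduces it to constants, plus a multiple $\lesssim\epsilon_J$ of the nominal costs. We add to $Z$ a polynomial field with divergence $u$. This proves the estimates on $Y$ and $v$.

\emph{Kinetic term.} In the header the sites have size $\delta^3\times\delta$ and lie within $2\delta$ of $z_0$. In local coordinates, the integral of $A$ over a pass is therefore $\kappa\delta^{-6}b^{-2}\partial_x\otimes\partial_x$, with a relative error $\lesssim\delta^{0.99}$. The same relative bound holds for the derivatives of $A$. The other stages contribute a relative amount $\preceq\rho$. Let $A_s$ be the sum of the pull-backs of $b^{-2}\partial_x\otimes\partial_x$ over the passes of the unit, and $\bar\kappa=(1+\sigma_0)\delta^{-6}\kappa_i$. The first two passes give independent directions, whence the lower bound.
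\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for $i=0,1,2$]
Let $\gamma=\rho^2$. The new coordinates $(x,y)$ are those of the intermediate system divided by $\gamma$. By repeating the gate $\mathrm{diag}(2,1/2)$ we reach the \emph{stretch} $\ell$, where the old coordinates are $(\ell x,\gamma^2y/\ell)$. At the stretch $\gamma^{2/(j+1)}$, the gate $u_j^1$ acts as $u_j^1$ on the new coordinates. At the stretch $\gamma^{1/2}$, the old cost $t\gamma^{-1/2}x$ is the new cost $tx$. So all the steps used in Lemma \ref{approx} are available in the new coordinates, with stretches at most $\gamma^{1/2}$.

The string of a letter realizes the word of Lemma \ref{approx} for its version $i+1$, with negligible error, and with the costs multiplied by a number $\theta$. The string of $R$ is the unit of $R$. The string of the header consists of two \emph{excursions}, that is, stretches followed by their inverses, one along each axis. They reach a stretch between $4C_2/n$ and $8C_2/n$, where $C_2$ is a constant larger than twice the norms of the $Ds(0)$, $s\in S$. All strings have length $\lesssim1$. We pad them with identity units to a common length $U$.

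Pull back the tensors $\bar\kappa A_s$ of these two excursions, add them, and take the $xx$ entry at $z_0$. The result is $\bar\kappa\gamma^{-4}$ up to absolute powers of $P$. We define $\theta$ so that $\theta$ times this number is $\kappa_{i+1}$. So $\theta\asymp\rho^{31},\rho^{45},\rho^{45}$ in the three cases.

The walls are negligible in all strings but the header, since the stretch is small. In the header their sum is non-negative, and negligible on $2D$ by the choice of $k_0$. We cut it off outside of $D$, remove the outer part, and count the rest as an error.

We now merge the stages of each string, and divide the action by $\theta$. At the stretch $\ell$, pull-back preserves $\eu$ and divergences. It multiplies fields by at most $\gamma^{-2}$, and $A$ by at most $\ell^2\gamma^{-4}$. By Lemma \ref{approx}, the remaining partial products cost a factor $\lesssim1$ in the scaled norms. The accumulated cost is $\lesssim\theta$. From (\ref{gauge}) and Lemma \ref{first}, the new quantities satisfy
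\begin{align*}
\epsilon_Y'&\preceq|\lambda|+e\gamma^{-2}+\kappa_{i+1},&
\|v'\|&\preceq(\epsilon_Y+\kappa)/\theta+|\lambda|+e\gamma^{-2}+\kappa_{i+1},\\
\epsilon_J'&\preceq\epsilon_Y^2+\kappa+\theta\epsilon_J,&
|\lambda'|&\lesssim|\lambda|+\epsilon_J+\rho^{76}.
\end{align*}
Thus $\epsilon_Y'\preceq\rho^{71}$, $\|v'\|\preceq\rho^8$, and $\epsilon_J'\preceq\rho^{77},\rho^{100},\rho^{137}$ respectively.

By (\ref{kin}), $|\kappa'/\kappa_{i+1}-\xi|\leq\delta^{0.9}$. The norm of $A'$ is $\lesssim\kappa'$ in the header and $\lesssim\gamma\kappa'$ elsewhere. The old momenta involved are $\preceq\theta\gamma^{-2}\kappa_{i+1}^{-1/2}$, which is less than $\rho^{10}\kappa_i^{-1/2}$. The new system is of type $i+1$.
\end{proof}

In these three steps $\lambda$ has grown and $\kappa/\kappa_i$ has drifted. The fourth step corrects both, through the terms $\partial_pQ(du)$ and $Q(du)$ of (\ref{gauge}).

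\begin{proof}[Proof of Proposition \ref{key} for $i=3$]
We take $\gamma=\rho^{40}$ and define $\theta$ as before, so that $\theta\asymp\rho^{63}$. Call \emph{pause} the excursion along the $x$ axis to the stretch $\rho^2$. By (\ref{kin}), the integral of $A^{yy}$ over a pause is $\xi a_0$, with a relative error $\lesssim\delta^{0.99}$, where $a_0\asymp\rho^{18}$ is a known number. The spatial derivatives of $A^{yy}$ have integral $\lesssim\rho^2a_0$. We make two changes in the strings.

\emph{Correction of $\kappa$.} Define $\beta\asymp\rho^{22}$ by $a_0\beta^2\rho=\theta$. Each cost $\theta tx$ is replaced by the sequence
$$\text{cost }u,\quad\text{pause},\quad\text{cost }-u,\quad\text{cost }2\theta tx,\qquad u=\beta y(1+t\rho x).$$
Costs of degree two or three are obtained from linear ones by a bounded number of shears, as in $x^j=(y+x^j)-y$. The term $-Q(du)$, integrated over the pause, is $-\frac12\xi a_0\beta^2(1+t\rho x)^2$ to leading order. Up to a constant, it equals $-\xi\theta tx$ with an error $\lesssim\theta\delta^{0.99}$. We move its linear part into the gauge. The sequence then has the cost $(2-\xi)\theta tx$.

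We therefore divide the action by $(2-\xi)\theta$, and obtain
$$\kappa'/\kappa_0=\xi(2-\xi)+O(\delta^{0.9})=1+O(\delta^{0.9}).$$

\emph{Correction of $\lambda$.} In the new coordinates, the units $\hat t_\pm$ translate $y$ by $\pm T$, where $T=mL\lambda/(\tau\gamma)$. Together with the costs $\pm\beta_1y^3$, they produce the cost $u_1=\beta_1((y+T)^3-y^3)$. We append to the header the sequence
$$\text{cost }u_1,\quad\text{pause},\quad\text{cost }-u_1 .$$
We choose $\beta_1$ so that $6a_0\beta_1T=-q\lambda$. It does not depend on $\lambda$, and $|\beta_1|\asymp\rho^{22}$. Over the pause, the divergence of $\partial_pQ(du_1)$ has integral $-\xi q\lambda$, with a relative error $\lesssim\delta^{0.99}$. Its non-constant part is $\preceq\rho^2|\lambda|$.

It remains to list the other terms, before the division of the action.
\begin{itemize}
\item The errors of Lemma \ref{first} give $\preceq|\lambda|+e\gamma^{-2}\preceq\rho^{56}$ in $Y$. They give $\preceq\rho^{70}+\rho^{56}\beta$ in $v$, and $\preceq\rho^{136}$ in the divergence, apart from $q\lambda$.
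\item While $u$ and $u_1$ are built or removed, we have $A\preceq\kappa\gamma^{-3}\asymp\rho^{54}$. This gives $\preceq\rho^{76}$ in $Y$ and $\preceq\rho^{98}$ in $v$.
\item During a pause, $\partial_pQ(du)$ is $\preceq\rho^{40}$. Its divergence is only $\preceq\kappa\beta\gamma^{-2}\asymp\rho^{116}$. Indeed its $x$ component has this size, $\partial_yu$ does not depend on $y$, and a derivative in $y$ of the old coefficients gains $\gamma^2/\ell$.
\item The accumulated nominal cost gives $\preceq\rho^{81}$ in $Y$ and $\preceq\rho^{103}$ in $v$. The term $Q(du_1)$ is smaller still.
\end{itemize}
The old momenta are $\preceq\beta\gamma^{-2}\asymp\rho^{-58}$, far below $\kappa_3^{-1/2}=\rho^{-87}$. So the dependence of $A$ on $p$ does not affect these bounds.

We conclude that $\epsilon_Y'\preceq\rho^{40}$, $\epsilon_J'\preceq\rho^{76}$, $\|v'\|\lesssim\delta^{0.99}$, and
$$|\lambda'|\lesssim\big(|1-\xi|+\delta^{0.99}\big)|\lambda|+\rho^{75.5}\lesssim\delta^{0.4}\rho^{75}.$$
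The pauses contribute $\lesssim\rho^4\kappa'$ to $A'$. The new system is of type $0$.
\end{proof}

\section{Minimizing curves}\label{min}

We prove Theorem B. Realize the letters of $\mathbf w$, in the version $0$, by a Hamiltonian $p\cdot X-w$ on successive time intervals, and $R$ by the gluing. Add $\frac12a(t)|p|^2$, where $a>0$ has integral $\kappa_0$ on the interval of the header and is very small elsewhere. This is $h_0$. In the coordinates and the gauge carried by $X$ and $w$, each $h$ as in the Theorem is a system $\mathcal S_0$ of type $0$, with $\Sigma$ in place of the disc of radius $n$.

Proposition \ref{key} gives systems $\mathcal S_j$, with periods $T_j=q^jT_0$ and units of action $W_j$, where $W_{j+1}\leq\rho W_j$. The functions of time dropped on the way to $\mathcal S_j$ have means $c_j$, and $|c_{j+1}-c_j|T_{j+1}\lesssim W_j$. We add a constant to $h$ so that $c_j\to0$, and we restore these means in the actions. Per period, this adds a term $\lesssim1$ in $\mathcal S_j$, and at most $1$ in the intermediate system.

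Follow $\dot z=Y$ from $z_0$ for one period of $\mathcal S_j$. This curve stays in $D$ at every level, so none of the removed costs affects it. It is a curve of $\mathcal S_0$, with duration $T_j$ and action bounded independently of $j$. Hence the minimal mean action is at most $0$.

\begin{lem}\label{lower}
The curves of $\mathcal S_j$ have action at least $-P^C$, with $C$ absolute. Each closed curve of $\mathcal S_0$ has positive action.
\end{lem}

\begin{proof}
Consider the curves of duration at most $T$. The bound is obvious when $T_j\geq T$. We assume it for $\mathcal S_{j+1}$, and deduce it for $\mathcal S_j$ in three steps. Each step defines \emph{bad} pieces of a curve.

(a) Consider a curve of the intermediate system, with $|z|\leq C_2$ at the beginning of each unit. Cut it into periods $T_{j+1}$. The walls are non-negative and the other costs are $\lesssim\rho$. So each period, or part of a period, has action at least $\mathcal E-2$. Call a period bad if $\mathcal E\geq10$.

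On a good period, (\ref{dev}) shows that the curve is close to a nominal orbit in the new coordinates, because $(\sqrt\kappa+e)\gamma^{-2}\preceq\rho^7$. The two excursions of the header then force $|x|,|y|\leq n/3$. So a run of good periods is a curve of $\mathcal S_{j+1}$, and its action is at least $-1$. The total action is at least the number of bad periods minus $5$.

(b) Consider a curve of $\mathcal S_j$ which follows the program, with $\zeta$ in a fixed small disc. Use the coordinate $z=\zeta/b'$, and subtract the function of time dropped in Lemma \ref{first}. On a unit, this amounts to subtracting the cost of the origin, up to $O(1)$. If the energy of a unit exceeds a suitable absolute power of $P$, then its action is at least $P$, and we call it bad.

Otherwise, (\ref{dev}) shows that each gate is executed up to an error less than $\rho$. Half of its program consists of initial waits. So, by (\ref{quad}), a gate which starts at $z$ costs at least $\eta|z|^2/2-O(1+|z|)$. If one gate of a corrected word starts outside of a large fixed disc, the action of the word is thus at least $1$. If not, the curve is close to a nominal orbit along the whole word. In both cases the action of the word is at least $-O(1)$.

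For a corrected wall, the total quadratic cost of a nominal orbit, minus that of the origin, is $\sigma_0|z|^{k_0}+O(\eta|z|^k)$ for $|z|\leq1$, and at least $-O(\eta)$ everywhere. If $\eta$ is small, the action of the wall is therefore at least
$$\tfrac12\min(|z|^{k_0},1)-\delta^{1/2}.$$
We also call the unit bad if all its walls start with $|z|\geq\tau$. Since there are $P^2-1$ of them and $\tau^{k_0}=1/P$, its action is then at least $P/4$.

A good unit starts with $|z|\leq C_2\tau$, so (a) applies to the runs of good units. The gauge at their ends is $O(n^2)$, hence their action is at least $-P^{1/2}$. The total action is at least the number of bad units minus $P^C$.

(c) Consider any curve of $\mathcal S_j$. Call a pass bad if its energy, or the cost of one guard or test, is at least $B$. Each pass has action at least $-P^C$, and a bad one at least $B-P^C$.

In a good pass, the curve is near one of the points $(x_i,y_i)(0)$. This point determines the instruction and the index $i$, and the pass sends it to the next one. After at most $m+1$ good passes the curve is in an integer site $a$, where the test forces the instruction to be $d_a$. From then on it follows the program. By (b), a run of good passes has action at least $-P^C$.

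None of these exponents depends on $B$, since guards and tests vanish on the region of Lemma \ref{first}, and the terms coming from $\mathcal S_{j+1}$ carry a factor $\rho$. We choose $B$ to be a larger power of $P$. The total action is then at least the number of bad passes minus $P^C$. This completes the induction.

Now extend a closed curve periodically, and apply (c), (b) and (a) at the levels $j=0,1,\dots$ At the first step where a bad piece occurs, bad pieces have positive frequency, so the mean action is positive. If none ever occurs, the curve follows the program at every level. Its position then determines the time modulo $T_j$, so its period is a multiple of every $T_j$. This is impossible.
\end{proof}

So no closed curve is minimizing. By (c), bad passes have frequency zero for a minimizing measure, which therefore lies above $D$. Theorem B is proved.

\section{Autonomous Hamiltonians}\label{aut}

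We prove Theorem A. We use the basic facts of weak KAM theory for time-periodic Hamiltonians \cite{B3}: the existence of equi-Lipschitz solutions, and the upper semi-continuity of the Ma\~n\'e set. Gluing by an isometry makes no difference to them.

Let $d=\dim M$. On $\Sigma\times(\Rm/\pi\Zm)^{d-3}$, with additional variables $(\xi,\nu)$, set
$$\tilde h_0=h_0+\tfrac12|\nu|^2-\Omega^2\sum\sin^2\xi_l,$$
normalized to have critical value $0$. If $d\geq4$, the gluing also reverses $\xi_1$. The tube $\mathcal T=\{z\in3D,\ |\xi|\leq1\}$ of the mapping torus is then the product of a ball and a circle. If $d=3$, it is a solid Klein bottle. In both cases it embeds in $M$. Let $\mathcal T'=\{z\in2D,\ |\xi|\leq1/2\}$.

Let $\tilde h$ be a $C^r$-small perturbation of $\tilde h_0$, supported in a given compact set. Its minimizing measures lie near $\{\xi=\nu=0\}$, which contains the Ma\~n\'e set of $\tilde h_0$. If $\Omega$ and $r$ are large, a large compact part of this manifold persists as a $C^{K+10}$-close locally invariant manifold, which contains all the orbits staying nearby \cite{F}. By Moser's argument, it has coordinates in which the Poincar\'e--Cartan form is $p\,dz-h\,dt$ plus an exact form, where $h$ is close to $h_0$. We extend $h$ by a cut-off.

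The minimizing measures of each of $h$ and $\tilde h$ are invariant for the other, with the same action. So they coincide. By Theorem B, they lie above the interior of $\mathcal T'$, and none is periodic.

Let $\Psi\geq0$ be a smooth function on $\mathcal T$ which vanishes exactly on $\mathcal T'$ and is very large near $\partial\mathcal T$. The function
$$\exp(p_t+\tilde h_0-\Psi)-1$$
has positive definite Hessian in the momenta. We make it superlinear by a convex term vanishing on a large ball. We then interpolate, very near $\partial\mathcal T$, with $|p|^2-1$ for a metric on $M$. This defines $H_0$.

Let $H$ be close to $H_0$. For small $E$, on a large compact set, the level $\{H=E\}$ has an equation $p_t+\tilde h_E-\Psi=0$, with $\tilde h_E$ close to $\tilde h_0-\log(1+E)$. By continuity we can choose $E$ so that $\tilde h_E$ has critical value $0$. Let $u$ be a weak KAM solution of $\tilde h_E$, vanishing at some point. Its Lipschitz norm is bounded independently of $\Psi$. Cutting it off where $\Psi$ is large, we obtain a sub-solution of $H=E$ on $M$ which is strict outside of $\mathcal T'$. It calibrates the minimizing orbits of $\tilde h_E$, so $E=\alpha(H)$.

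The orbits of the Aubry set of $H$ are calibrated by every critical sub-solution, see \cite{B1}. They thus lie above $\mathcal T'$, on the graph of $du$, where $\dot t>0$. So none of them is a fixed point. A periodic one would be a periodic orbit of $\tilde h_E$ with zero action, which we have excluded. \qed

\appendix
\section{Approximation by polynomial shears}

\begin{lem}\label{approx}
There is an absolute integer $c$ with the following property. Given $G'$ and $K$, there is a finite set of gates, consisting of the $u_j^{\pm1}$, $1\leq j\leq3$, and of elements of $SL_2(\Qm)$, such that for large $n$:
\begin{enumerate}
\item Each $n$-letter other than $R$ is within $n^{-G'}$, in $C^{K+2}$ on the disc of radius $2n$, of a word of at most $n^c$ of these gates and real costs $tx$. The partial products have $C^j$ norms $O(n^{cj})$, for $1\leq j\leq K+2$.
\item Each cost $tx$, $|t|\leq1$, is given up to $n^{-G'}$ by at most $n$ diagonal gates and costs $\pm x$, with partial products bounded by $n^2$.
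\end{enumerate}
For a cost letter $tf$, all the costs in (1), and their bounds, are multiplied by $t$.
\end{lem}

We always include the quarter turn, $\mathrm{diag}(2,1/2)$ and their inverses in this set.

\begin{proof}
Below, $C$ is absolute, and ``accurate'' means accurate to any prescribed power of $n$.

\emph{Real coefficients.} The commutator with $\mathrm{diag}(\mu,1/\mu)$ multiplies the coefficient of a shear or of a linear cost by a number $\nu$, which is small when $\mu\in\Qm$ is close to $1$. So the coefficient $\nu^l$ requires $O(2^l)$ gates. Expand $t$ in base $\nu$, to $O(\log n/|\log\nu|)$ places. If $\mu$ is close enough to $1$, this proves (2), and the same statement for $u_j^t$. In particular all of $SL_2(\Rm)$ is available.

\emph{Sums.} Let $X=\sum X_l$ have $n^C$ terms. Assume that the $X_l$ and the flow of $X$ have $C^j$ norms $O(n^{C(j+1)})$. For each order $o$ there is a splitting formula \cite{S}, with $O(1)$ flows of each $X_l$, which gives $\exp(\epsilon X)$ up to $O((\epsilon n^{C})^on^{CK})$ in $C^{K+2}$. We take $\epsilon=n^{-C-1}$ and $o$ large, and repeat the formula $1/\epsilon$ times. The errors are propagated by the flow of $X$. So the result is accurate, and the partial products obey bounds of the same form. Only constant factors in the length and in these bounds depend on $o$.

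Homogeneous polynomials are sums of powers of linear forms. So this applies to the short-time flows of quadratic and cubic Hamiltonians, and to the twist generated by the square of a positive quadratic form.

\emph{Decomposition.} Let $f$ define the letter, with $f(0)=0$. Expand it in a Fourier series of period $10n$, truncated at the frequency $n^2$. Since $df(0)=0$, $f$ is accurately a combination of the functions
$$e^{iX}-1-iX=X^2g_2(X^2)+X^3g_3(X^2),$$
where $X$ is a linear form. The $g_j$ have bounded derivatives on $[-1,\infty)$. We cut them off and expand them in Fourier series as well. This reduces us to the functions $X^je^{itX^2}$, $j=2,3$.

Let $X'$ be a conjugate linear form, and $\zeta=X+i\epsilon X'$. Our function is the value at $\epsilon=0$ of $\zeta^je^{it|\zeta|^2}$. It is accurately extrapolated from the values at $O(1)$ positive multiples of $n^{-C}$. Finally $\zeta^je^{it|\zeta|^2}=\zeta^j\circ\Phi$, where $\Phi:\zeta\mapsto\zeta e^{it|\zeta|^2/j}$ is a twist.

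Thus $f$ is accurately a sum of $n^C$ terms $f_l\circ\Phi_l$, where $f_l$ is a real form of degree $2$ or $3$ and all coefficients are at most $n^C$. Each term, as a Hamiltonian or as a cost, is obtained from $f_l$ by conjugation with $\Phi_l$. Costs add exactly, and Hamiltonians are added by splitting.
\end{proof}

\section{Exchanges of rectangles}\label{exch}

We place a unit square in $D/2$, away from the origin and invariant under $R$. It is divided into columns of width $\omega$. The binary digits of a column form the \emph{register}.

\subsection*{Cuts and guards}
Let $\epsilon$ be a small constant and $s=3\epsilon^{-1}\log(1/\omega)$. The flow of the field $s^{-1}\tanh(sx)\partial_x$ satisfies $\sinh(sx_t)=e^t\sinh(sx)$. In time $\epsilon s$, it moves points by at most $\epsilon$, and sends $\{|x|\geq\omega/100\}$ into $\{|x|\geq\epsilon/2\}$. After a fixed cut-off, its derivative is still at least $1/2$. Its cotangent lift is therefore a word of $O(\log P)$ ordinary letters which \emph{opens} the cut $x=0$.

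The images of $\omega/100$ and $\omega/50$ are at a distance of order $1/s$. So an ordinary cost, placed between this word and its inverse, can be equal to $B$ within $\omega/100$ of the cut, or on one side of it, and vanish beyond $\omega/50$. This is a guard. A first guard penalizes all the points outside of a neighbourhood of the square.

Once a bounded number of parallel cuts are open, we move the pieces apart and undo the flow on each of them. We can then apply an affine area-preserving map to each piece, and assemble them by the inverse procedure. In the same way we cut the annulus along a radius and map it onto the square. The intermediate moves are fixed Hamiltonian diffeomorphisms, which are products of autonomous ones \cite{Ba}.

Each such exchange is preceded by guards along the boundaries of its pieces. It then acts by its formula on every point where the guards cost less than $B$. Its partial products have Lipschitz constants $\preceq1$. By the formula for $x_t$, they have $C^j$ norms $(\log P)^{O(j)}$ on the central part of each column, in coordinates which make that column a unit square.

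\subsection*{Operations on the register}
The baker map moves the first digit of $x$ to $y$. Conjugating the permutations of eight vertical strips by its powers, we obtain all permutations of the values of three consecutive digits. These act on the columns by translations, and generate the reversible circuits \cite{To}. With $O(\log P)$ work digits, additions and comparisons take $(\log P)^{O(1)}$ letters, and so does each entry of a table. Guards check that the work digits are initially zero.

\subsection*{Local operations}
A small translation of one half of the square is a local translation controlled by a digit. The map $(x+t\omega y,y)$, with $y$ measured from the middle, is the same local shear in all columns. After $\log_2(1/\omega)$ baker maps the columns are rows, and we obtain the transposed shear. The letter $R$ is the local reflection. These maps generate all local linear maps of determinant $\pm1$. In the same two positions, ordinary costs restrict the point to a fixed small neighbourhood of the center of its column.

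\end{document}
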